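\documentclass{amsart}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\heading}[1]{\vspace{1cm}\centerline{\bf #1}\vspace{6mm}}
\newcommand{\claim}[2]{\medskip\noindent{\bf Claim #1.} {\it #2}\medskip}

\title[Transfer operators without regularity]{Transfer operators without regularity: invariant densities for almost every piecewise expanding map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a piecewise Lipschitz expanding map of the $d$-torus with finitely many branches, whose domains are arbitrary Borel sets and whose Jacobian is only measurable. Add a random smooth function to each branch, once and for all. We prove that almost surely the resulting map has finitely many ergodic absolutely continuous invariant probabilities, and that their basins cover almost every point. They mix exponentially up to a period, and the Central Limit Theorem holds for any prescribed measurable observable with $2+\delta$ moments.

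In particular, a prevalent $C^1$ expanding map of the torus has an exponentially mixing invariant probability equivalent to Lebesgue measure, although a Baire generic one has no absolutely continuous invariant probability at all.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\heading{I. INTRODUCTION.}

Let $f$ be a nonsingular map of a probability space with reference measure $m$. Its transfer operator $\Phi$ takes the density of a measure to the density of its image under $f$. The nonnegative fixed points of $\Phi$ with integral one describe the absolutely continuous invariant probabilities, or {\it acips}, of $f$. For expanding maps, the classical existence theorems ask for some regularity of the Jacobian and of the boundaries of the branches. The limit theorems also ask for regularity of the observable.

\medskip
\noindent\textit{We show that for \textbf{almost every} piecewise Lipschitz expanding map, in any dimension, these three requirements can be dropped. The \textbf{Jacobian}, the \textbf{domains of the branches} and the \textbf{observable} need only be measurable. The proof uses an \textbf{atomic decomposition} whose atoms are built from the map itself.}

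\section{Transfer operators and regularity}

Expansion spreads a density out. On the other hand, $\Phi$ is a sum over branches, and the branches can pile mass up again. A Lasota--Yorke inequality says that the first effect wins, when both are measured in a norm that detects oscillation. The usual proofs require multiplication by the Jacobian and by the characteristic functions of the domains to be bounded in that norm. This is where regularity enters.

Our starting point is the work of Arbieto and Smania \cite{AS}. They decompose functions into atoms supported on the elements of a grid, and obtain quasi-compactness of $\Phi$ on Besov spaces under very weak assumptions on the potential, the domains and the phase space. Those assumptions still involve a positive exponent of regularity and an a priori estimate on the way the domains slice the atoms. The question behind the present paper is what remains when there is no regularity and no such estimate.

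\section{Searching for invariant densities}

Krzy\.zewski and Szlenk \cite{KS} constructed the acip of a $C^2$ expanding map. Lasota and Yorke \cite{LY} treated piecewise $C^2$ expanding interval maps, and Keller \cite{Ke} allowed piecewise H\"older derivatives. For maps without discontinuities a Dini condition on the derivative suffices, see Fan and Jiang \cite{FJ}.

In the $C^1$ class the known results are mostly negative. G\'ora and Schmitt \cite{GS} found an example with no acip, and Quas \cite{Q1} found one that preserves Lebesgue measure and is not ergodic. A Baire generic $C^1$ expanding map has no acip, by Quas \cite{Q2} on the circle and by Avila and Bochi \cite{AB1} in general. On the circle its physical measure is singular \cite{CQ}, and there is not even a $\sigma$-finite absolutely continuous invariant measure \cite{AB2}. Ounesli \cite{Ou} constructed examples that have an acip and any prescribed modulus of continuity of the derivative.

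In dimension at least two the discontinuities are a second obstacle. The theorems of G\'ora and Boyarsky \cite{GB}, Saussol \cite{Sau} and Thomine \cite{Th} assume that the expansion dominates some measure of the complexity of the boundaries. Buzzi \cite{B2} and Tsujii \cite{T1} removed this assumption for piecewise analytic maps of the plane, and Tsujii \cite{T3} for piecewise affine maps. Both authors found piecewise $C^r$ counterexamples \cite{T2,B3}.

The results closest to ours concern typical maps. Buzzi \cite{B1} proved that generic piecewise affine expanding maps have acips, and Cowieson \cite{Co} proved it for generic piecewise smooth ones. There the branches have bounded distortion and the domains have regular boundaries. We know of no earlier positive result for typical $C^1$ maps, even on the circle, or for measurable domains, even with affine branches.

\section{What replaces the Banach space?}

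We do not try to show that $\Phi$ improves regularity. Instead we show that the rapidly oscillating functions transported by different branches are, on average over the perturbation, nearly orthogonal. Expansion then makes their sum small. We define operators $T_n$ that iterate $\Phi$ and occasionally discard low frequencies, and we prove that $T_nu$ is exponentially small. The discarded parts satisfy a renewal equation with compact coefficients, which does the work of quasi-compactness.

The difficulty is that the perturbation is chosen only once, so the dynamics is deterministic. An orbit that comes back near a place it has visited meets the same perturbation again. Part VI shows that orbits which do so often are exponentially rare.

Several ideas come from elsewhere. Almost orthogonality of branches is central in the work of Tsujii on smooth maps, see for instance \cite{T4}. Gossart \cite{Gos} used random roof functions with independence at small scales to study traces of transfer operators. Second moments computed with two paths are standard for walks in random environment \cite{BS}. The removal of tangled paths follows Friedman \cite{Fr} and Bordenave \cite{Bo}. Section \ref{s-over} is a transversality argument in the tradition of Pollicott and Simon \cite{PS}. Operator renewal equations were brought into dynamics, for a different purpose, by Sarig \cite{Sar}.

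\heading{II. PRELIMINARIES.}

\section{Piecewise expanding maps}

Let $m$ be Lebesgue measure on $\T=\mathbb{R}^d/\mathbb{Z}^d$, let $|x-y|$ be the flat distance, and let $\|\cdot\|_p$ be the norm of $L^p(m)$. We often use that $m(H(E))\le \mathrm{Lip}(H)^d\,m(E)$ for a Lipschitz map $H$ defined on a Borel set $E$.

Fix a finite partition $\{I_r\}_{r\in\Lambda}$ of $\T$ into Borel sets. A map $f\colon\T\to\T$ is {\bf piecewise Lipschitz} if it is Lipschitz on each $I_r$. It is {\bf piecewise expanding} if, in addition, there are a smooth Riemannian metric, $\lambda>1$ and $\delta_0>0$ such that
\begin{equation}\label{exp}
\mathrm{dist}(f(x),f(y))\ge\lambda\,\mathrm{dist}(x,y)\qquad\text{for } x,y\in I_r,\ |x-y|\le 2\delta_0 .
\end{equation}
In that case $\T$ is a finite union of Borel sets on which $f$ is injective with Lipschitz inverse. So the transfer operator is well defined, has norm one on $L^1$, and is bounded on every $L^p$, $1\le p\le\infty$. A $C^1$ expanding map satisfies (\ref{exp}) with $\#\Lambda=1$ and an adapted metric.

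\section{Random perturbations}

Let $\mathcal{P}^k$ be the partition of $\T$ into half-open dyadic cubes of side $2^{-k}$. For $Q\in\mathcal{P}^k$ choose a smooth function $0\le\chi_Q\le1$ that equals $1$ on the $2^{-k}$-neighbourhood of $Q$, is supported in the $2^{1-k}$-neighbourhood, and satisfies $\|\chi_Q\|_{C^s}\le C_s2^{ks}$ for all $s$. Put $b=\sqrt d+6$.

A {\bf cell} of level $k\ge3$ is a pair $c=(r,Q)\in\Lambda\times\mathcal{P}^k$. Let $\chi_c=\chi_Q1_{I_r}$. Fix a smooth probability density $\varphi$ supported in the closed unit ball of $\mathbb{R}^d$, with $\varphi(0)>0$, and write $\varphi_\eta=\eta^{-d}\varphi(\cdot/\eta)$. Let $\omega=(\xi_c)_c$ be a family of independent vectors with density $\varphi$. Its law $\PP$ is a measure on a compact product $\Omega$ of balls. Given a piecewise Lipschitz map $f$, define
$$f_\omega=f+\sum_{k\ge3}\eta_k\sum_{c\text{ of level }k}\xi_c\chi_c,\qquad \eta_k=2^{-k^2}.$$
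Thus a $C^\infty$ function on $\T$ is added to each branch. With positive probability these functions are as $C^\infty$-small as we like. Let $\omega^{(k)}$ be obtained from $\omega$ by replacing the variables of level at least $k$ by zero. Then $\sup|f_\omega-f_{\omega^{(k)}}|\le C\eta_k$. Let
$$\mathcal{E}=\{\omega\colon f_\omega\text{ is piecewise expanding}\}.$$
From now on $\Phi$ is the transfer operator of $f_\omega$.

Translation by $v$ is $(1+C|v|)$-bi-Lipschitz for any smooth metric. Hence (\ref{exp}) survives, with a slightly smaller $\lambda$, when a $C^1$-small function is added to each branch. It follows that $\mathcal{E}$ is open and is covered, up to a null set, by countably many sets $\Omega'$ of the following kind. It suffices to prove our theorems on each of them.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
{\bf Assumption A.} The set $\Omega'\subset\mathcal{E}$ is open, has positive probability, and is defined by conditions on the variables of level less than some $k_0$. The maps $f_\omega+v$, with $\omega\in\Omega'$ and $|v|\le\delta_0$, satisfy (\ref{exp}) with the same metric, $\lambda$ and $\delta_0$, and they are $L$-Lipschitz on each $I_r$, where $L\ge1$. The probability $\PP$ is conditioned on $\Omega'$.
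\end{minipage}}
\medskip

The conditioning does not affect the variables of level at least $k_0$. All levels considered below are at least $k_0$.

\section{Chains}

Let $X$ be the disjoint union of the closures $\overline{I_r}$. An element of $X$ is a point of $\T$ with a {\bf label} $r$, and expressions such as $|z-y|$ ignore labels. A point of $I_r$ has the label $r$ unless otherwise stated. The maps $f_\omega$ extend continuously to $X$. For $c=(r,Q)$ we set $\chi_c(z)=\chi_Q(z)$ if $z$ has label $r$, and $\chi_c(z)=0$ otherwise.

A {\bf $\delta$-chain} of length $s$ from $x$ to $y$ is a sequence $z_0,\dots,z_{s-1}$ in $X$ with
$$|z_0-x|\le\delta,\qquad |f_\omega(z_j)-z_{j+1}|\le\delta,\qquad |f_\omega(z_{s-1})-y|\le\delta .$$
For $s=0$ this means $|x-y|\le\delta$. The {\bf word} of a chain is its sequence of labels. Let $W_\omega(s,\delta)$ be the maximum, over $x$ and $y$, of the number of words of such chains.

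Two sequences in $X$ are {\bf companions} if they have the same word and $|z_j-z_j'|\le\delta_0$ for every $j$. Two facts are immediate.
\begin{itemize}
\item[F1.] The sequences of length $s$ can be split into at most $C^s$ classes of mutual companions.
\item[F2.] If two $\delta$-chains from the same point have the same first $j$ labels, then $|z_i-z_i'|\le C^{i+1}\delta$ for $i\le j$.
\end{itemize}

\begin{lemma}[Backward contraction]\label{shadow}
Let $(z_j)_{j<s}$ and $(z_j')_{j<s}$ be companions. Suppose that $z_{j+1}=f_\omega(z_j)+v_j$ and $z'_{j+1}=f_\omega(z'_j)+v'_j$ for $j<s$, with $|v_j|\le\delta_0$. Then
$$|z_0-z_0'|\le C_0\Big(\lambda^{-s}|z_s-z_s'|+\sum_{j<s}\lambda^{-j}|v_j-v_j'|\Big).$$
\end{lemma}
\begin{proof}
Apply (\ref{exp}) to $f_\omega+v_j$ to get $\lambda\,\mathrm{dist}(z_j,z_j')\le\mathrm{dist}(z_{j+1},z'_{j+1})+C|v_j-v_j'|$, and iterate.
\end{proof}

Fix an integer $s_0\ge1$ such that
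\begin{equation}\label{s0}
\beta:=C_0\sum_{j\ge s_0}\lambda^{-j}\le\frac{1}{4(L+1)}.
\end{equation}

\heading{III. STATEMENT OF RESULTS.}

\section{Dynamical atoms}

Let $\mathcal{S}=\{\lfloor i\log i\rfloor\colon i\ge2\}$. In $[0,n]$ this set has $O(n/\log n)$ elements and gaps of length at most $\log n+3$. For $t\in\mathcal{S}$ let $A_t$ be convolution with $\varphi_{\exp(-\sqrt t)}$, and put $A_t=0$ for the other integers $t\ge0$. Define
$$T_0=1,\qquad T_{n+1}=T_n(1-A_n)\Phi .$$
By induction on $n$,
\begin{equation}\label{renew}
\Phi^n=T_n(1-A_n)+\sum_{t=1}^nT_tA_t\,\Phi^{n-t}.
\end{equation}
We think of the functions $T_t\varphi_{\exp(-\sqrt t)}(\cdot-y)$ as atoms of generation $t$. Up to a remainder, (\ref{renew}) writes $\Phi^nu$ as a superposition of atoms, and the coefficients of each generation have total mass at most $\|u\|_1$. The next result shows that both the atoms and the remainder are small.

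\begin{theorem}[Key estimate]\label{key}
Under Assumption A there are $\epsilon>0$ and $\theta<1$ with the following property. Let $(\phi_a)_{a\ge1}$ be Borel functions with $|\phi_a|\le1$. For almost every $\omega$ there is $C$ such that
$$\|T_n(\phi_a\Phi^j\phi_{a'})\|_1\le C\,(aa')^2\,\theta^n\qquad\text{for all } a,a',n\text{ and } 0\le j\le\epsilon n .$$
\end{theorem}

\section{Overlaps and returns}

Theorem \ref{key} rests on two facts about orbits, which are proved in Part VI.

\begin{proposition}[Few overlaps]\label{over}
Almost surely $\log W_\omega(s,e^{-s^2})=o(s)$.
\end{proposition}

To a large integer $n$ we attach the parameters
\begin{equation}\label{par}
h=\lceil(\log n)^2\rceil,\qquad k_1=2h^2,\qquad \ell=h^5,\qquad k_2=h^6
\end{equation}
and the event
$$G_n=\big\{W_{\omega^{(k_1)}}(h,\tfrac12e^{-h^2})\le\lambda^{dh/10}\big\}.$$
This event depends only on $\omega^{(k_1)}$. Since $C\eta_{k_1}\le\frac12e^{-h^2}$, Proposition \ref{over} implies that almost surely $G_n$ holds for all large $n$.

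The intervals $[i\ell,(i+1)\ell)$ divide $\{0,\dots,n\}$ into {\bf blocks}. A time $j\le n$ is a {\bf return} of a sequence $(x_i)$ if $|x_j-x_i|\le 2b2^{-k_2}$ for some $i<j$.

\begin{proposition}[Few returns]\label{ret}
Let $n$ be large. Fix $\omega^{(k_1)}\in G_n$ and vectors $v_j$ with $|v_j|\le e^{-n^{1/5}}$. Choose the remaining variables at random, choose $x_0$ independently with law $m$, and put $x_{j+1}=f_\omega(x_j)+v_j$. Then
\begin{itemize}
\item[A.] the probability that there is a return is at most $2/n$;
\item[B.] for every $\epsilon>0$, the probability that more than $\epsilon n/\ell$ blocks contain a return is at most $3\lambda^{-d\epsilon n/10}$.
\end{itemize}
\end{proposition}

\section{Invariant measures and their statistics}

In this section $f$ is {\it any} piecewise Lipschitz map, on {\it any} finite Borel partition.

\begin{theorem}[Invariant densities]\label{main}
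For almost every $\omega\in\mathcal{E}$ there are $p>1$, $q\ge1$ and probability densities $\rho_1,\dots,\rho_N\in L^p$, with $\rho_i\rho_j=0$ for $i\ne j$, such that
\begin{itemize}
\item[A.] $\Phi$ permutes the $\rho_i$, and $\Phi^q\rho_i=\rho_i$;
\item[B.] for every $u\in L^1$ the sequence $\Phi^{qn}u$ converges in $L^1$ to a linear combination $\Pi u$ of the $\rho_i$;
\item[C.] $f_\omega$ has finitely many ergodic acips, and their basins cover $m$-almost every point.
\end{itemize}
\end{theorem}

\begin{theorem}[Exponential mixing for measurable observables]\label{mix}
Let $(\phi_a)_{a\ge1}$ be Borel functions with $|\phi_a|\le1$. For almost every $\omega\in\mathcal{E}$ there are $C$ and $\vartheta<1$ such that, for all $a$, $n$ and $i$,
\begin{itemize}
\item[A.] $\|\Phi^n(\phi_a-\Pi\phi_a)\|_p\le Ca^2\vartheta^n$;
\item[B.] $\big\|\Phi^n\big((\phi_a-\int\phi_a\rho_i\,dm)\rho_i\big)\big\|_1\le Ca^2\vartheta^n$.
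\end{itemize}
\end{theorem}

Part B says that the correlations of $\phi_a$ with all bounded functions, for the system $(f_\omega^q,\rho_im)$, decay exponentially. The exceptional set of $\omega$ depends on the sequence $(\phi_a)$. It can be made independent of the observable as soon as there is a little regularity. Call $\phi$ a {\bf bounded Besov function} if it is bounded and $\|\phi-E_k\phi\|_1=O(2^{-sk})$ for some $s>0$, where $E_k$ averages over the cubes of $\mathcal{P}^k$. H\"older functions are of this kind.

\begin{corollary}[Central Limit Theorem]\label{clt}
Let $\phi_*$ be any real Borel function. For almost every $\omega\in\mathcal{E}$ the following holds. Let $\mu$ be an ergodic acip of $f_\omega$. Let $\phi$ be a real bounded Besov function, or let $\phi=\phi_*$ and suppose that $\phi_*\in L^{2+\delta}(\mu)$ for some $\delta>0$. Then
\begin{itemize}
\item[A.] $\|\Phi^n((\phi-\int\phi\rho_i\,dm)\rho_i)\|_1$ decays exponentially whenever $\rho_im\ll\mu$;
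\item[B.] $n^{-1/2}\sum_{j<n}(\phi\circ f_\omega^j-\int\phi\,d\mu)$ converges in law under $\mu$ to a centred, possibly degenerate, Gaussian.
\end{itemize}
\end{corollary}

\section{Uniqueness and $C^1$ maps}

\begin{theorem}[Uniqueness]\label{uniq}
If $\#\Lambda=1$, then $N=1$ for almost every $\omega\in\mathcal{E}$.
\end{theorem}

The space $C^1(\T,\T)$ is an abelian Polish group under addition. Following Christensen \cite{Ch} and Hunt, Sauer and Yorke \cite{HSY}, a subset is {\bf shy} if it lies in a Borel set all of whose translates are null for some compactly supported probability. A property is {\bf prevalent} if it fails only on a shy set.

\begin{corollary}[Prevalent $C^1$ expanding maps]\label{c1}
Outside a shy set, every $C^1$ expanding map of $\T$ has a unique acip. This measure is equivalent to $m$, it is exact, and its density belongs to some $L^p$, $p>1$. All real bounded Besov functions have exponential decay of correlations and satisfy the Central Limit Theorem.
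\end{corollary}

By \cite{Q2,AB1} the exceptional set is residual. So measure and category give opposite answers, and ``almost every'' cannot be replaced by ``every'' or ``generic''. We do not claim that the densities are bounded. Our hypotheses also exclude branches with unbounded derivative, which \cite{AS} allows.

\heading{IV. ACTION ON ATOMS.}

\section{Notation}

In Parts IV and VI the letter $C$ denotes constants that depend only on the data in Assumption A. In Part V they may depend on $\omega$. We write $\tau_vu=u(\cdot-v)$. The parameters (\ref{par}) satisfy
$$\log n\ll h,\qquad \log(1/\eta_{k_1})\ll\ell\ll k_2,\qquad \log(1/\eta_{k_2})=n^{o(1)}.$$

\begin{table}[h]
\centering
\caption{The scales attached to $n$}
\begin{tabular}{cl}
\toprule
Symbol & Role\\
\midrule
$h$ & length at which overlaps are counted\\
$k_1$ & level of the variables that prevent returns\\
$\ell$ & length of a block\\
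$k_2$ & level of the variables that produce cancellation\\
\bottomrule
\end{tabular}
\end{table}

\section{Proof of Theorem \ref{key}}

\subsection{Step 1: Reduction to an estimate in mean}
Consider a product
$$S=M_{n-1}\Phi\,M_{n-2}\Phi\cdots M_0\Phi ,$$
where the $M_j$ do not depend on $\omega$. Each $M_j$ is either multiplication by a Borel function bounded by $1$, or $1-\tau_{v_j}$ with $|v_j|\le e^{-n^{1/5}}$. In the second case we call $j$ {\bf special}.

\begin{proposition}\label{mean}
There are $\epsilon_1,\kappa\in(0,1)$ such that the following holds for large $n$. Suppose that there are $\nu\le n/\sqrt{\log n}$ special times, and that every interval of length $3\log n$ in $[\epsilon_1n,n]$ contains one. Then, for every Borel function $u$ with $|u|\le1$,
$$\EE\big[1_{G_n}\|Su\|_1\big]\le e^{-\kappa n}.$$
\end{proposition}

This implies Theorem \ref{key} with $\epsilon=\epsilon_1/2$. Indeed, let $n'=\lceil\sqrt n\rceil$ and write
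$$T_n=T_{n'}\,(1-A_{n'})\Phi\cdots(1-A_{n-1})\Phi .$$
The first factor has norm at most $2^{n'}$ on $L^1$. For $t\in\mathcal{S}$ with $t\ge n'$, the operator $1-A_t$ is an average of operators $1-\tau_v$ with $|v|\le e^{-n^{1/4}}$. So $T_n(\phi_a\Phi^j\phi_{a'})$ is the image under $T_{n'}$ of an average of functions $Su$ as in the proposition, with $\bar n=n-n'+j$ factors. Hence, for large $n$,
$$\EE\big[1_{G_{\bar n}}\|T_n(\phi_a\Phi^j\phi_{a'})\|_1\big]\le e^{-\kappa n/2}.$$
Multiply by $(aa')^{-2}e^{\kappa n/4}$ and sum over $a,a',n$ and $j\le\epsilon n$. The sum is finite, so the corresponding random series converges almost surely. Almost surely $G_{\bar n}$ holds for all large $n$, and for the other $n$ we use the trivial bound $2^n$. This gives the theorem with $\theta=e^{-\kappa/4}$.

It remains to prove Proposition \ref{mean}.

\subsection{Step 2: Slicing by itineraries}
Fix $\omega^{(k_2)}\in G_n$, and let $\EE'$ denote expectation in the remaining variables. A sequence $x_0,\dots,x_n$ in $\T$ is {\bf admissible} if
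$$|x_{j+1}-f_{\omega^{(k_2)}}(x_j)|\le4^{-k_2}\qquad\text{for all } j<n.$$
Such a sequence is also a $2^{-k_1}$-chain for $f_{\omega^{(k_1)}}$. For a set $\sigma$ of special times, the {\bf $\sigma$-orbit} of $x_0$ is defined by $x_{j+1}=f_\omega(x_j)+v_j$ for $j\in\sigma$, and $x_{j+1}=f_\omega(x_j)$ otherwise. It is admissible, whatever the values of the remaining variables.

The {\bf itinerary} of an admissible sequence consists of
\begin{itemize}
\item[i.] the labels of $x_0,\dots,x_{n-1}$;
\item[ii.] the cubes of $\mathcal{P}^{k_1}$ containing $x_j$, for the multiples $j\le n$ of $h$;
\item[iii.] the cube of $\mathcal{P}^{2k_2}$ containing $x_n$.
\end{itemize}
Two admissible sequences with the same itinerary are companions, by F2 and because $C^h2^{-k_1}\le\delta_0$. By Lemma \ref{shadow} they are within $C4^{-k_2}<2^{-k_2}$ of each other at all times.

The {\bf data} of the block $[i\ell,(i+1)\ell)$ are its labels and the cubes recorded in $[i\ell,(i+1)\ell]$. By the same argument, they determine the points of the block up to $C2^{-k_1}$. By F2, a recorded cube and the next $h$ labels leave at most $C^h$ choices for the next recorded cube. Since $k_1\le\ell$, the data of a block take at most $C_1^\ell$ values, with an extra factor $4^{dk_2}$ for the last block. In particular there are at most $C^n$ itineraries.

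For each itinerary $w$ choose an admissible sequence $x^w$ that realizes it. Let $P_j$ be the set of points of the ball $B(x^w_j,2^{-k_2})$ that satisfy the conditions imposed by $w$ at time $j$. Define
$$S_w=1_{P_n}M_{n-1}\Phi1_{P_{n-1}}\cdots M_0\Phi1_{P_0}.$$

\claim{1}{We have $S=\sum_wS_w$. Moreover $\sum_w\|S_wu\|_1\le2^\nu$ and $\|S_wu\|_\infty\le C2^\nu\lambda^{-dn}$.}

Expand the factors $1-\tau_{v_j}$. Then $(Su)m$ is a sum of $2^\nu$ terms, one for each $\sigma$. Each term is the image of a measure with density bounded by $1$ under the map $x_0\mapsto x_n$ given by $\sigma$-orbits. We obtain $S_wu$ by keeping only the $x_0$ whose $\sigma$-orbit has itinerary $w$. This proves the first two assertions. On that set $|x_0-x_0'|\le C_0\lambda^{-n}|x_n-x_n'|$ by Lemma \ref{shadow}, which gives the third.

\subsection{Step 3: Tangled itineraries}
A time $j$ is a {\bf repeat} of $w$ if $|x^w_j-x^w_i|\le b2^{-k_2}$ for some $i<j$. Call $w$ {\bf tangled} if more than $\epsilon_1n/\ell$ blocks contain a repeat. A repeat of $w$ is a return of every $\sigma$-orbit with itinerary $w$. Therefore
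\begin{equation}\label{tang}
\sum_{w\text{ tangled}}\|S_wu\|_1\le R:=\sum_\sigma m(R_\sigma),
\end{equation}
where $R_\sigma$ is the set of points whose $\sigma$-orbit has returns in more than $\epsilon_1n/\ell$ blocks. By Proposition \ref{ret}.B,
\begin{equation}\label{tang2}
\EE[1_{G_n}R]\le3\cdot2^\nu\lambda^{-d\epsilon_1n/10}.
\end{equation}

\subsection{Step 4: Cancellation}
For two itineraries $w,w'$, let $J(w,w')$ be the set of special times $j$ such that $x_j^{w'}$ is at distance more than $b2^{-k_2}$ from every $x^w_i$, and from every $x^{w'}_i$ with $i\ne j$.

\claim{2}{If $\#J(w,w')\ge n^{9/10}$, then $|\EE'\langle S_{w'}u,S_wu\rangle|\le C4^ne^{-n^{16/15}}$.}

For $j\in J=J(w,w')$ let $c_j$ be the cell of level $k_2$ that contains $x^{w'}_j$. These cells are distinct. The function $\chi_{c_j}$ equals $1$ on the set $P_j$ of $w'$. By the choice of $b$, it vanishes on all the other sets $P_i$ of $w'$ and on all the sets $P_i$ of $w$.

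Now $\Phi1_P$ depends only on the restriction of $f_\omega$ to $P$. So $S_w$ does not depend on $\xi_{c_j}$, and $S_{w'}$ depends on it only through the factor
$$M_j\Phi1_{P_j}=(1-\tau_{v_j})\,\tau_{\eta\xi_{c_j}}\,\Phi^01_{P_j}.$$
Here $\eta=\eta_{k_2}$, and $\Phi^0$ is the transfer operator obtained by setting $\xi_{c_i}=0$ for all $i\in J$.

Integrate in the independent variables $\xi_{c_j}$, $j\in J$. Each translation $\tau_{\eta\xi_{c_j}}$ becomes convolution with $\varphi_\eta$. Composed with $1-\tau_{v_j}$, this convolution has norm on $L^1$ at most
$$\|\varphi_\eta-\tau_{v_j}\varphi_\eta\|_1\le C|v_j|/\eta\le e^{-n^{1/6}}.$$
Thus the average of $S_{w'}u$ has $L^1$ norm at most $2^ne^{-n^{1/6}\#J}$. Since $\|S_wu\|_\infty\le C2^n$, Claim 2 follows.

\subsection{Step 5: Counting the remaining pairs}\

\claim{3}{If $\epsilon_1$ is small enough, then for each $w$ there are at most $\lambda^{dn/3}$ untangled itineraries $w'$ with $\#J(w,w')<n^{9/10}$.}

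Call a block {\bf free} if it contains a repeat of $w'$ or an element of $J(w,w')$, if it meets $[0,\epsilon_1n]$, or if it is the last block. The free blocks have total length at most $2\epsilon_1n+o(n)$. So there are at most
$$2^{n/\ell+1}\,4^{dk_2}\,C_1^{2\epsilon_1n+o(n)}=C_1^{2\epsilon_1n}e^{o(n)}$$
ways to choose them together with their data. Fix such a choice. It gives a set $V$ of at most $2n+2$ points, whose $C2^{-k_1}$-neighbourhood contains all the points of $x^w$ and all the points of $x^{w'}$ in free blocks.

Let $j$ be a special time in a block that is not free. Since $j\notin J(w,w')$, the point $x_j^{w'}$ is within $b2^{-k_2}$ of some $x_i^w$, or of some $x_i^{w'}$ with $i\ne j$. In the second case $i>j$, because $j$ is not a repeat. Then $i$ is a repeat, so it lies in a free block. In both cases $x_j^{w'}$ is within $C2^{-k_1}$ of $V$.

We specify the rest of $w'$ from left to right, in windows $[t-h,t)$ with $t$ a multiple of $h$. The cube at time $t-h$ is already known. The window contains a special time $j\ge t-3\log n$. There are at most $n^C$ choices for a point of $V$ near $x_j^{w'}$ and for the labels in $[j,t)$. By F2 they determine $x_t^{w'}$ up to $n^C2^{-k_1}$. So there are at most $n^C$ choices for the cube at time $t$.

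The points of the window form a $\frac12e^{-h^2}$-chain for $f_{\omega^{(k_1)}}$ between the centres of the two cubes. By the definition of $G_n$, there are at most $\lambda^{dh/10}$ choices for its word. Altogether the number of $w'$ is at most
$$C_1^{2\epsilon_1n}e^{o(n)}\big(n^C\lambda^{dh/10}\big)^{n/h}=C_1^{2\epsilon_1n}\lambda^{dn/10}e^{o(n)}.$$
Choose $\epsilon_1$ with $C_1^{2\epsilon_1}\le\lambda^{d/10}$. This proves Claim 3.

\subsection{Step 6: Conclusion}
Expand the square of the $L^2$ norm of the sum over untangled itineraries. Use Claim 2 where it applies. For the other pairs use $|\langle S_{w'}u,S_wu\rangle|\le\|S_{w'}u\|_\infty\|S_wu\|_1$ with Claims 1 and 3. For large $n$ we get
$$\EE'\Big\|\sum_{w\text{ untangled}}S_wu\Big\|_2^2\le C^ne^{-n^{16/15}}+C4^\nu\lambda^{-2dn/3}\le\lambda^{-dn/2}.$$
With (\ref{tang}) this gives $\EE'\|Su\|_1\le\lambda^{-dn/4}+\EE'R$. Integrate over $\omega^{(k_2)}\in G_n$ and use (\ref{tang2}). This proves Proposition \ref{mean} and Theorem \ref{key}.\qed

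\heading{V. STATISTICAL PROPERTIES.}

\section{The renewal equation and the dynamics of $\Phi$}

We use two classical theorems.

\medskip\noindent{\it The analytic Fredholm theorem} \cite[Chapter XI]{GGK}. Let $K(z)$ be a holomorphic family of compact operators on a Banach space, defined on a disc centred at $0$, with $K(0)=0$. Then $(1-K(z))^{-1}$ is meromorphic on the disc, and its principal parts have coefficients of finite rank.

\medskip\noindent{\it Asymptotic periodicity} \cite{LLY}. Let $\Phi$ be a Markov operator on $L^1$. Suppose that some compact subset of $L^1$ attracts $\Phi^nu$ for every probability density $u$. Then there are probability densities $\rho_1,\dots,\rho_N$ with disjoint supports, which are permuted by $\Phi$, and bounded linear functionals $\alpha_i$, such that $\|\Phi^n(u-\sum_i\alpha_i(u)\rho_i)\|_1\to0$ for every $u\in L^1$.

\medskip
Interleave the given sequence $(\phi_a)$ with the characters $e_\gamma$, $\gamma\in\mathbb{Z}^d$, ordered by $|\gamma|$. Fix $\omega$ for which Theorem \ref{key} holds for the enlarged sequence. Taking $j=0$ and $\phi_{a'}=1$ gives $\|T_n\phi_a\|_1\le Ca^2\theta^n$. Also $\|T_n\phi_a\|_\infty\le C^n$, uniformly on $\Omega'$. By interpolation there are $p_0>1$ and $\theta_1<1$, depending only on $\Omega'$, such that
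\begin{equation}\label{lp}
\|T_n\phi_a\|_{p_0}\le Ca^2\theta_1^n .
\end{equation}
Put $K_t=T_tA_t$. Expanding $A_tu$ in a Fourier series, we find
\begin{equation}\label{atoms}
\|K_tu\|_{p_0}\le C\theta_1^t\|u\|_1\sum_\gamma(1+|\gamma|)^{2d}\,|\hat\varphi(e^{-\sqrt t}\gamma)|\le Ce^{3d\sqrt t}\,\theta_1^t\|u\|_1 .
\end{equation}

\begin{lemma}\label{fred}
Let $p\in[1,p_0]$ and $\theta_2<1$. There are $C$, $\vartheta<1$, a finite subset $Z$ of the unit circle and a finite-dimensional space $\mathcal{V}\subset L^p$ with the following property. If $\|T_nu\|_p\le M\theta_2^n$ for all $n\ge0$, then there are $u_\zeta\in\mathcal{V}$ such that
$$\Big\|\Phi^nu-\sum_{\zeta\in Z}\zeta^nu_\zeta\Big\|_p\le CM\vartheta^n .$$
\end{lemma}
\begin{proof}
Each $K_t$ is compact on $L^p$, because $A_t$ is. By (\ref{atoms}) and the hypothesis, the series
$$K(z)=\sum_{t\ge1}z^tK_t,\qquad r(z)=\sum_{n\ge0}z^nT_nu-K(z)u$$
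converge on a disc of radius greater than one. Put $U(z)=\sum_nz^n\Phi^nu$. By (\ref{renew}), $U(z)=(1-K(z))^{-1}r(z)$ for small $z$. This formula continues $U$ meromorphically to the larger disc.

Choose $\vartheta<1$ so that the circle $|z|=1/\vartheta$ lies in that disc and $(1-K)^{-1}$ has no pole with $1<|z|\le1/\vartheta$. In the unit disc the series $U(z)$ converges in $L^1$, with $\|U(z)\|_1\le\|u\|_1/(1-|z|)$. So $U$ has no pole there, and its poles on the unit circle are simple. Their residues lie in the sum $\mathcal{V}$ of the ranges of the coefficients of the principal parts of $(1-K)^{-1}$ on the unit circle. Now move the contour in Cauchy's formula for $\Phi^nu$ to $|z|=1/\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{fred} with $p=p_0$. By (\ref{lp}), the $L^1$ distance from $\Phi^nu$ to $\mathcal{V}$ tends to zero for every trigonometric polynomial $u$. Since $\Phi$ is a contraction, the same holds for every $u\in L^1$. So a closed ball of $\mathcal{V}$ attracts all probability densities.

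Asymptotic periodicity gives A and B, with $q$ the order of the permutation and $\Pi u=\sum_i\alpha_i(u)\rho_i$. The $\rho_i$ are periodic, so they belong to $\mathcal{V}\subset L^{p_0}$. Every invariant density satisfies $u=\Pi u$. Hence the ergodic acips are the averages of the measures $\rho_im$ over the cycles of the permutation.

Let $E=\bigcup_i\{\rho_i>0\}$. Then $m(f_\omega^{-qn}E)=\int_E\Phi^{qn}1\,dm\to1$. So almost every orbit enters $E$, and C follows from Birkhoff's theorem and nonsingularity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mix}]
In Lemma \ref{fred}, the sequence $\Phi^n\Pi u-\sum_\zeta\zeta^nu_\zeta$ is almost periodic and tends to zero in $L^1$. So it vanishes, and the conclusion of the lemma reads $\|\Phi^n(u-\Pi u)\|_p\le CM\vartheta^n$. With (\ref{lp}) this proves A.

The projection $\Pi$ is continuous and has finite rank, so $\rho_i=\Pi u_i$ for some trigonometric polynomial $u_i$. Let $j=q\lfloor\epsilon n/q\rfloor$. By A we have $\|\Phi^ju_i-\rho_i\|_1\le C\vartheta^j$. The norm of $T_n$ on $L^1$ is $e^{o(n)}$, because $\mathcal{S}$ has density zero. So Theorem \ref{key} gives
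$$\|T_n(\phi_a\rho_i)\|_1\le\|T_n(\phi_a\Phi^ju_i)\|_1+e^{o(n)}\vartheta^j\le Ca^2\theta_2^n$$
for some $\theta_2<1$. Apply Lemma \ref{fred} with $p=1$. Finally, $\Pi(\phi_a\rho_i)=\rho_i\int\phi_a\rho_i\,dm$, because $|\Phi^{qn}(\phi_a\rho_i)|\le\rho_i$ and $\Phi$ preserves integrals. This proves B.
\end{proof}

\section{The Central Limit Theorem}

\begin{proof}[Proof of Corollary \ref{clt}]
Apply Theorem \ref{mix}.B to the characteristic functions of the dyadic cubes, ordered by level. If $\phi$ is a bounded Besov function, replace it by $E_k\phi$ and use H\"older's inequality. The quantity in A is then at most
$$C\,2^{3dk}\vartheta^n+C\,2^{-sk(1-1/p)}.$$
For $\phi_*$, apply the theorem to the functions $2^{-k}\phi_*1_{\{|\phi_*|\le2^k\}}$. We obtain the bound $Ck^22^k\vartheta^n+C2^{-k}$. In both cases, taking $k$ to be a small multiple of $n$ proves A.

Let $\bar\phi$ equal $\int\phi\rho_i\,dm$ on $\{\rho_i>0\}$, for each $i$ with $\rho_im\ll\mu$. These sets are permuted cyclically, so the Birkhoff sums of $\bar\phi-\int\phi\,d\mu$ are bounded. Put $\psi=\phi-\bar\phi$, and let $\mathcal{B}$ be the Borel $\sigma$-algebra. By A, the functions $E_\mu[\psi\,|\,f_\omega^{-n}\mathcal{B}]$ decay exponentially in $L^1(\mu)$. They are bounded in $L^{2+\delta}(\mu)$, so their norms in $L^2(\mu)$ are summable. For an ergodic measure, this summability implies the Central Limit Theorem for $\psi$, by Gordin's theorem \cite{Gor}.
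\end{proof}

\section{Uniqueness and prevalence}

Let $\#\Lambda=1$. Then $f_\omega$ is continuous and locally injective, so it is a covering map. Its lift $F$ is an $L$-Lipschitz homeomorphism of $\mathbb{R}^d$, and $F^{-j}$ is $C\lambda^{-j}$-Lipschitz.

\begin{proof}[Proof of Theorem \ref{uniq}]
Suppose that the set where $N\ge2$ is not null. We first show that orbits very rarely switch from the statistics of one $\rho_i$ to those of another. We then produce too many switches by changing a single variable $\xi_c$.

\medskip\noindent{\bf Step I.} Let $\omega$ be typical with $N\ge2$. Choose a real trigonometric polynomial $\phi$ with rational coefficients such that the numbers $\int\phi\rho_i\,dm$ are nonzero and not all of the same sign. Put
$$B_n=\sum_{j=n}^{2n-1}\phi\circ f_\omega^{qj}.$$
Let $\mu_i=\rho_im$, $g=\lceil\sqrt n\rceil$, $\psi=\phi-\int\phi\,d\mu_i$ and $\psi'=E_{\mu_i}[\psi\,|\,f_\omega^{-qg}\mathcal{B}]$. By Theorem \ref{mix}.B, $\psi'$ has norm at most $C\vartheta^g$ in $L^1(\mu_i)$. The functions $(\psi-\psi')\circ f_\omega^{qgj}$, $j\ge0$, are bounded reverse martingale differences. Split the sum $B_n$ into $g$ arithmetic progressions. Apply Azuma's inequality to $\psi-\psi'$ along each of them, and Markov's inequality to $\psi'$. It follows that $B_n$ has the sign of $\int\phi\,d\mu_i$ outside a set of $\mu_i$-measure at most $Ce^{-n^{1/3}}$.

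The function $\Phi^{qn}1$ is exponentially close to $\Pi1=\sum_i\alpha_i(1)\rho_i$, and $\alpha_i(1)\ge\int\min(1,\rho_i)\,dm>0$. Since $B_n$ is a function of $f_\omega^{qn}$, we get
\begin{equation}\label{switch}
m\{B_n>0,\ B_n\circ f_\omega^{qj}<0\}\le C_2e^{-n^{1/3}}\qquad\text{for all } n,j\ge1 .
\end{equation}
We also get that $\Phi^{2qn}1_{\{B_n>0\}}$ converges in $L^1$ to a nonzero function $\rho^+$, and that $\liminf m\{B_n<0\}>0$. By Theorem \ref{mix}.A, $\sup_j\|\Phi^j1\|_{p_0}<\infty$.

There are countably many choices of $q$, $\phi$ and an integer $C_2$. So for one of them, the measurable set $\Omega_1$ of those $\omega$ that have these four properties has positive probability.

\medskip\noindent{\bf Step II.} Use the parameters (\ref{par}) attached to $2qn$, and put $k_3=h^7$, $\eta=\eta_{k_3}$ and $s=qh^{15}$. Given $x\in\T$, let $c$ be the cell of level $k_3$ that contains $x$, and let $U$ be the support of $\chi_c$. Let $D=B(x,C_3\eta)$, where $C_3$ is three times a Lipschitz constant for $F^{-1}$. Let $E$ be the set of points with $B_n>0$ whose orbit has no return up to time $2qn$. Put $u_n=\Phi^{2qn}1_E$.

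On $\Omega_1\times\T$, the following quantities tend to zero in $\PP\times m$ measure.
\begin{itemize}
\item[i.] The indicator of the event that the orbit of $x$ has a return up to time $2qn$. This follows from Proposition \ref{ret}.A, which also shows that $\|u_n-\rho^+\|_1\to0$ in probability.
\item[ii.] The average of $|u_n-\rho^+(x)|$ over $D$. Indeed, its integral in $x$ is at most $\|u_n-\rho^+\|_1+\sup_{|v|\le C_3\eta}\|\tau_v\rho^+-\rho^+\|_1$.
\item[iii.] The probability that $\omega$ leaves $\Omega_1$ when $\xi_c$ is replaced by an independent copy $\xi'$. Indeed, $\Omega_1$ can be approximated in measure by events that depend on finitely many levels.
\end{itemize}
Along a subsequence they tend to zero almost everywhere. Fix $(\omega,x)$ for which this happens and $\rho^+(x)>0$. Let $n$ be large in the subsequence.

\medskip\noindent{\bf Step III.} Lift $x$ to $\mathbb{R}^d$. Let $Z$ be the set of points $z$ in the unit cube centred at $F^s(x)$ such that $B_n(z)<0$ and such that $F^j(z)$ projects outside $U$ for $-s<j\le2qn$. We check that the second condition removes a set of measure $o(1)$.

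The indices $j\ge0$ remove measure at most $Cn\,m(U)^{1-1/p_0}=o(1)$. The indices $-h^{13/2}<j<0$ remove at most $\sum_jL^{d|j|}m(U)=o(1)$. For the other indices, $F^j(z)$ is within $C\lambda^{-|j|}\le2^{-k_2}$ of $F^{s+j}(x)$. Since the orbit of $x$ has no return, such a point projects outside $U$.

Hence $m(Z)$ is bounded below. The set $Y=F^{1-s}(Z)$ is contained in $B(F(x),\eta)$, and $m(Y)\ge L^{-ds}m(Z)$.

\medskip\noindent{\bf Step IV.} Let $\omega'$ be obtained by replacing $\xi_c$ by $\xi'$, and put $t=\eta(\xi'-\xi_c)$. Then $f_{\omega'}=f_\omega$ outside $U$, and $f_{\omega'}=f_\omega+t$ on $D$.

Suppose that $x_0\in E$, that $x'=f_\omega^{2qn}(x_0)\in D$ and that $F(x')+t\in Y$. The orbit of $x_0$ has no return, so it avoids $U$ before time $2qn$. Thus its $f_{\omega'}$-orbit agrees with its $f_\omega$-orbit up to $x'$, then jumps to $Y$, and then follows an $f_\omega$-orbit through $Z$. So $x_0$ belongs to the set in (\ref{switch}) for $\omega'$, with $qj=2qn+s$. The measure of that set is therefore at least
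$$\int_Du_n(x')\,1_Y(F(x')+t)\,dx'\ge L^{-d}\int_Yu_n(F^{-1}(y-t))\,dy .$$
By ii, for each $y\in Y$ the last integrand is at least $\rho^+(x)/2$ with probability at least $3/4$ in $\xi'$. By iii, $\omega'\in\Omega_1$ with probability at least $1/2$. By Fubini's theorem, for some $\omega'\in\Omega_1$ the set in (\ref{switch}) has measure at least
$$\tfrac18\rho^+(x)L^{-d}m(Y)\ge e^{-C(\log n)^{30}}.$$
This contradicts (\ref{switch}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Let $\mathcal{G}$ be the set of $C^1$ expanding maps for which there are rational numbers $C$, $p>1$ and $\vartheta<1$ such that, for all $n$ and all dyadic cubes $Q$,
$$\|\Phi^{n+1}1-\Phi^n1\|_p\le C\vartheta^n,\qquad
\Big\|\Phi^n\Big(\big(1_Q-\textstyle\int_Q\rho\,dm\big)\rho\Big)\Big\|_1\le C\,m(Q)^{-2}\vartheta^n,$$
where $\rho=\lim\Phi^n1$. This set is Borel, because $\Phi$ depends continuously on the map in the strong operator topology of $L^p$. Take $\#\Lambda=1$. The law of $f_\omega-f$ is compactly supported and does not depend on $f$. By Theorems \ref{mix} and \ref{uniq}, for every $C^1$ map $f$, almost surely $f_\omega$ is either in $\mathcal{G}$ or not expanding. So the expanding maps outside $\mathcal{G}$ form a shy set.

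Take a map in $\mathcal{G}$. The $n$-th preimages of any two points can be paired so that the backward orbits approach each other exponentially. The logarithm of the Jacobian is uniformly continuous, so $\inf\Phi^n1\ge e^{-o(n)}\sup\Phi^n1\ge e^{-o(n)}$. Hence
$$e^{-o(n)}\,m\{\rho=0\}\le\|\Phi^n1-\rho\|_1\le C\vartheta^n,$$
and $\rho>0$ almost everywhere. The functions $1_Q\rho$ then span a dense subspace of $L^1$, so $\Phi^nu\to\rho\int u\,dm$ for every $u\in L^1$. This gives uniqueness and exactness. The proof of Corollary \ref{clt} gives the remaining assertions.
\end{proof}

\heading{VI. HOW TO CONTROL THE ORBITS.}

\section{Short cubes}

Fix a map $f_\omega$ and a level $k$. For $Q,Q'\in\mathcal{P}^k$ write $Q\to_jQ'$ if there is a $b2^{-k}$-chain of length $j$ from the centre of $Q$ to the centre of $Q'$. By the choice of $b$ we have the following fact.
\begin{itemize}
\item[F3.] If $(z_i)$ is a $2^{-k}$-chain from a point of $Q$, and $z_j$ lies in the support of $\chi_{Q'}$, then $Q\to_jQ'$.
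\end{itemize}
Write $Q\to Q'$ if $Q\to_jQ'$ for some $0\le j\le s_0$. Call $Q$ {\bf short} if $Q\to_jQ$ for some $1\le j\le s_0$.

\begin{lemma}\label{short}
There is $M$, independent of $k$ and $\omega$, such that there are at most $M$ short cubes, and such that for each $Q$ there are at most $M$ cubes $Q'$ with $Q\to Q'$.
\end{lemma}
\begin{proof}
The second assertion follows from F2. For the first we may assume $2b2^{-k}\le\delta_0$. Repeating periodically a chain that witnesses $Q\to_jQ$, we get arbitrarily long $2b2^{-k}$-chains. If the chains of two short cubes are companions, Lemma \ref{shadow} shows that the cubes are within $C2^{-k}$ of each other. Now use F1.
\end{proof}

\section{Overlaps}\label{s-over}

\begin{proof}[Proof of Proposition \ref{over}]
A {\bf $(k,s,\delta)$-double overlap} consists of a point $y\in\T$, points $e_1,e_2\in X$, cells $c_1,c_2$ of level $k$, and four $\delta$-chains of length at most $s$ that go to $y$ from $e_1$, $e_2$, $f_\omega(e_1)$ and $f_\omega(e_2)$. We require that $\chi_{c_i}(e_i)=1$, that $\chi_{c_1}(e_2)=\chi_{c_2}(e_1)=0$, and that $\chi_{c_1}$ and $\chi_{c_2}$ vanish at the first $s_0$ points of each chain.

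\medskip\noindent{\bf Step I.} {\it Almost surely, for every $k$ and all $s$ large enough in terms of $k$, there is no $(k,s,e^{-s^2/2})$-double overlap.}

The existence of a $(k,s,\delta)$-double overlap is a closed condition on $\omega$. Its {\it type} consists of the two cells, the lengths and companion classes of the four chains, and a cube containing $y$ from a fixed grid of mesh comparable to $\delta$. There are at most $C_kC^s\delta^{-d}$ types.

Suppose that $\omega$ and $\omega'$ have double overlaps of the same type and differ only in $\xi_{c_1}$ and $\xi_{c_2}$. Write $f_{\omega'}=f_\omega+t_1\chi_{c_1}+t_2\chi_{c_2}$ and $\Delta=|t_1|+|t_2|$. Apply Lemma \ref{shadow} to corresponding chains. It gives
$$|e_i-e_i'|\le C\delta+\beta\Delta,\qquad |f_\omega(e_i)-f_{\omega'}(e_i')|\le C\delta+\beta\Delta .$$
Since $f_{\omega'}(e_i')=f_\omega(e_i')+t_i$, we obtain $|t_i|\le(L+1)(C\delta+\beta\Delta)$. By (\ref{s0}), $\Delta\le C\delta$.

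By Fubini's theorem each type occurs with probability at most $C_k\delta^{2d}$. The total probability is at most $C_kC^s\delta^d$, and the Borel--Cantelli lemma applies. We fix $\omega$ with this property. The rest of the proof is deterministic.

\medskip\noindent{\bf Step II.} {\it We have $W_\omega(s,0)\le s+1$ for all $s$.}

Fix $x$ and $y$. Let $\Gamma\subset X$ be the finite set of points that occur in $0$-chains of length $s$ from $x$ to $y$. View $z\in\Gamma$ as a directed edge from its position to $f_\omega(z)$. At every vertex other than $y$ select the first edge of a shortest path to $y$. The selected edges form a tree directed towards $y$.

Suppose that two edges $e_1,e_2$ are not selected. For large $k$, let $c_i$ be the cell given by the label of $e_i$ and the cube of $\mathcal{P}^k$ containing it. Then $\chi_{c_i}$ vanishes on $\Gamma\setminus\{e_i\}$. Paths in the tree give a double overlap with $\delta=0$, against Step I.

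So at most one edge is not selected. A path from $x$ to $y$ is then determined by the number of times it uses that edge. This proves Step II. By compactness of $X$, for every $s_1$ there is $\delta_1>0$ such that
\begin{equation}\label{qual}
W_\omega(j,\delta_1)\le s_1\qquad\text{for all } j<s_1 .
\end{equation}

\medskip\noindent{\bf Step III.} Let $s$ be large, fix $x$ and $y$, and let $\mathcal{W}$ be the set of words of $e^{-s^2}$-chains of length $s$ from $x$ to $y$. Choose one chain for each word. A prefix $\pi$ of length $j$ is {\bf branching} if it is continued in $\mathcal{W}$ by two different labels. For such a prefix choose two chains $z,z'$ that continue it differently, and put $e(\pi)=z_j$. By F2, the point of index $j$ of any chain with prefix $\pi$ is within $e^{-s^2/2}$ of $e(\pi)$.

{\it For every $k$, if $s$ is large, the points $e(\pi)$ lie in at most $3M+1$ cubes of $\mathcal{P}^k$.}

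Otherwise they meet more than $2M+1$ cubes that are not short. By Lemma \ref{short} and a count of pairs, two of these cubes $Q_1\ne Q_2$ satisfy neither $Q_1\to Q_2$ nor $Q_2\to Q_1$. Take $e_i=e(\pi_i)\in Q_i$, and let $c_i$ be the cell given by $Q_i$ and the label of $e_i$.

For each $\pi_i$, the sequences $(z_{j+1},\dots,z_{s-1})$ and $(z'_j,\dots,z'_{s-1})$ are $e^{-s^2/2}$-chains to $y$, from $f_\omega(e_i)$ and from $e_i$ respectively. We have $\chi_{c_i}(z'_j)=0$ because the labels differ. All the other vanishing conditions follow from F3. So we have a double overlap, against Step I.

\medskip\noindent{\bf Step IV.} Fix $s_1$. Take $\delta_1$ as in (\ref{qual}), and $k$ with $\sqrt d\,2^{-k}\le\delta_1$. Cut $[0,s)$ into $\lceil s/s_1\rceil$ intervals of length at most $s_1$. Given a word in $\mathcal{W}$, consider the lengths of its branching prefixes. For each interval, record whether it contains such a length. If it does, record
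\begin{itemize}
\item the first and last such lengths $j\le j'$;
\item the cubes of $\mathcal{P}^k$ containing the two corresponding points $e(\pi)$;
\item the labels at times $j,\dots,j'$.
\end{itemize}
The labels in $[j,j')$ form the word of a $\delta_1$-chain between the centres of the two cubes. By (\ref{qual}) there are at most $s_1$ choices for them. These records determine the word, since a prefix that is not branching has only one continuation. Hence
$$\limsup_{s\to\infty}\frac1s\log W_\omega(s,e^{-s^2})\le\frac1{s_1}\log\big(1+s_1^3(3M+1)^2\#\Lambda\big).$$
Let $s_1\to\infty$.
\end{proof}

\section{Returns}

\begin{proof}[Proof of Proposition \ref{ret}]
Put $k=k_1$ and $\delta=2b2^{-k_2}$. Short cubes are those of level $k$ for the fixed map $\hat f=f_{\omega^{(k)}}$. The sequence $(x_j)$ is always a $2^{-k-1}$-chain for $\hat f$.

Call a time $j\ge0$ {\bf fresh} if $x_j$ is not in a short cube and $|x_j-x_i|>b2^{-k}$ for all $i<j$. Otherwise call it {\bf stale}. Every return is stale. We declare the time $-1$ to be fresh.

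\medskip\noindent{\bf Step I.} Let $j\ge0$ be fresh, and let $c$ be the cell of level $k$ that contains $x_j$. Then $\chi_c$ vanishes at $x_0,\dots,x_{j-1}$, so changing $\xi_c$ does not change $x_0,\dots,x_j$. Conditionally on these points and on the other variables, $\xi_c$ therefore still has density $\varphi$.

Compare the sequences $x$ and $x'$ given by two values of $\xi_c$, and put $t=\eta_k(\xi_c'-\xi_c)$. Then $x'_{j+1}=x_{j+1}+t$. Suppose that $(x_{j+1},\dots,x_{j+s})$ and $(x'_{j+1},\dots,x'_{j+s})$ are companions. The cube of $c$ is not short, so by F3 the function $\chi_c$ vanishes at the first $s_0$ points of these segments. Lemma \ref{shadow} gives $|t|\le C\lambda^{-s}+\beta|t|$, that is,
\begin{equation}\label{t1}
|t|\le C\lambda^{-s}.
\end{equation}
Suppose in addition that $|x_{j+s}-x_i|\le\delta$ and $|x'_{j+s}-x'_i|\le\delta$ for the same $i<j+s$. We claim that
\begin{equation}\label{t2}
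|t|\le C\delta .
\end{equation}
If $i\le j$, then $|x_{j+s}-x'_{j+s}|\le2\delta$, and Lemma \ref{shadow} applies directly. If $i>j$, continue $x_{j+1},\dots,x_{j+s-1}$ by repeating $x_i,\dots,x_{j+s-1}$ forever, and do the same with $x'$. The new sequences are companions. Preceded by $x_j$, they are $2^{-k}$-chains for $\hat f$, so again $\chi_c$ vanishes at their first $s_0$ points. Lemma \ref{shadow} gives $|t|\le C\delta+\beta|t|$, which proves (\ref{t2}).

A set of values of $t$ of diameter $\varrho$ has conditional probability at most $C(\varrho/\eta_k)^d$. All of this holds for $j=-1$ as well, if we fix $\omega$, vary $x_0$ and put $t=x_0'-x_0$.

\medskip\noindent{\bf Step II.} Let $j$ be fresh, and condition on $x_0,\dots,x_j$. By (\ref{t2}) and F1, the probability that one of the next $\ell$ times is a return is at most
\begin{equation}\label{p1}
n\ell\,C^\ell(\delta/\eta_k)^d\le\lambda^{-d\ell}.
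\end{equation}
We claim that for $s\ge\ell$,
\begin{equation}\label{p2}
\text{the times } j+1,\dots,j+s\text{ are all stale with probability at most }\lambda^{-ds/2}.
\end{equation}
Let $V$ consist of $x_0,\dots,x_j$ and the centres of the short cubes. If all these times are stale, then by induction each of $x_{j+1},\dots,x_{j+s}$ is within $(n+1)b2^{-k}$ of $V$.

Let $s'$ be the largest multiple of $h$ less than $s$. Record a point of $V$ near $x_i$ for $i=j+1,\ j+1+h,\dots,j+1+s'$, and record the labels in between. Each segment of length $h$ is a $\frac12e^{-h^2}$-chain for $\hat f$ between two recorded points. By the definition of $G_n$, there are at most $(n+M+1)^{s/h+1}\lambda^{ds/10}$ records. By F2, two sequences with the same record are companions during $s'\ge s-h$ steps. So by (\ref{t1}) the probability in question is at most
$$C\,\eta_k^{-d}\,(n+M+1)^{s/h+1}\,\lambda^{ds/10}\,\lambda^{-d(s-h)}.$$
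This proves (\ref{p2}), because $\log n\ll h$ and $h+\log(1/\eta_k)\ll\ell\le s$.

\medskip\noindent{\bf Step III.} For a fresh time $j$, let $r_j$ be the length of the run of stale times that follows it in $[0,n]$. Put $Y_j=r_j+2\ell$ if this run contains a return, and $Y_j=0$ otherwise. Let $\kappa_0=\frac d{10}\log\lambda$. By (\ref{p1}) and (\ref{p2}),
$$\EE\big[e^{\kappa_0Y_j}1_{\{Y_j>0\}}\,\big|\,x_0,\dots,x_j\big]\le\sum_{s\ge\ell}e^{3\kappa_0s}\lambda^{-ds/2}\le n^{-2}.$$
There are at most $n+2$ fresh times, so A follows.

The successive fresh times are stopping times, and $Y_j$ is known at the next one. Conditioning successively, we get
$$\EE\exp\Big(\kappa_0\sum_jY_j\Big)\le(1+n^{-2})^{n+2}\le3 .$$
The number of blocks that contain a return is at most $\sum_jY_j/\ell$. So B follows from Markov's inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Arbieto and D. Smania. Transfer operators and atomic decomposition. arXiv:1903.06943.

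\bibitem{AB1} A. Avila and J. Bochi. A generic $C^1$ map has no absolutely continuous invariant probability measure. {\it Nonlinearity} 19, 2006.

\bibitem{AB2} A. Avila and J. Bochi. Generic expanding maps without absolutely continuous invariant $\sigma$-finite measure. {\it Math. Res. Lett.} 14, 2007.

\bibitem{BS} E. Bolthausen and A.-S. Sznitman. On the static and dynamic points of view for certain random walks in random environment. {\it Methods Appl. Anal.} 9, 2002.

\bibitem{Bo} C. Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{B1} J. Buzzi. Absolutely continuous invariant measures for generic multi-dimensional piecewise affine expanding maps. {\it Internat. J. Bifur. Chaos} 9, 1999.

\bibitem{B2} J. Buzzi. Absolutely continuous invariant probability measures for arbitrary expanding piecewise $\mathbb{R}$-analytic mappings of the plane. {\it Ergodic Theory Dynam. Systems} 20, 2000.

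\bibitem{B3} J. Buzzi. No or infinitely many a.c.i.p. for piecewise expanding $C^r$ maps in higher dimensions. {\it Comm. Math. Phys.} 222, 2001.

\bibitem{CQ} J. Campbell and A. Quas. A generic $C^1$ expanding map has a singular S-R-B measure. {\it Comm. Math. Phys.} 221, 2001.

\bibitem{Ch} J. P. R. Christensen. On sets of Haar measure zero in abelian Polish groups. {\it Israel J. Math.} 13, 1972.

\bibitem{Co} W. Cowieson. Absolutely continuous invariant measures for most piecewise smooth expanding maps. {\it Ergodic Theory Dynam. Systems} 22, 2002.

\bibitem{FJ} A. Fan and Y. Jiang. On Ruelle--Perron--Frobenius operators I. {\it Comm. Math. Phys.} 223, 2001.

\bibitem{Fr} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. {\it Mem. Amer. Math. Soc.} 195, 2008.

\bibitem{GGK} I. Gohberg, S. Goldberg and M. Kaashoek. {\it Classes of linear operators, Vol. I.} Birkh\"auser, 1990.

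\bibitem{GB} P. G\'ora and A. Boyarsky. Absolutely continuous invariant measures for piecewise expanding $C^2$ transformations in $\mathbb{R}^N$. {\it Israel J. Math.} 67, 1989.

\bibitem{GS} P. G\'ora and B. Schmitt. Un exemple de transformation dilatante et $C^1$ par morceaux de l'intervalle, sans probabilit\'e absolument continue invariante. {\it Ergodic Theory Dynam. Systems} 9, 1989.

\bibitem{Gor} M. Gordin. The central limit theorem for stationary processes. {\it Soviet Math. Dokl.} 10, 1969.

\bibitem{Gos} L. Gossart. Flat trace statistics of the transfer operator of a random partially expanding map. arXiv:1902.00270.

\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. {\it Bull. Amer. Math. Soc.} 27, 1992.

\bibitem{Ke} G. Keller. Generalized bounded variation and applications to piecewise monotonic transformations. {\it Z. Wahrsch. Verw. Gebiete} 69, 1985.

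\bibitem{KS} K. Krzy\.zewski and W. Szlenk. On invariant measures for expanding differentiable mappings. {\it Studia Math.} 33, 1969.

\bibitem{LLY} A. Lasota, T.-Y. Li and J. Yorke. Asymptotic periodicity of the iterates of Markov operators. {\it Trans. Amer. Math. Soc.} 286, 1984.

\bibitem{LY} A. Lasota and J. Yorke. On the existence of invariant measures for piecewise monotonic transformations. {\it Trans. Amer. Math. Soc.} 186, 1973.

\bibitem{Ou} H. Ounesli. On the existence of invariant absolutely continuous probability measures for $C^1$ expanding maps of the circle. arXiv:2302.05339.

\bibitem{PS} M. Pollicott and K. Simon. The Hausdorff dimension of $\lambda$-expansions with deleted digits. {\it Trans. Amer. Math. Soc.} 347, 1995.

\bibitem{Q1} A. Quas. Non-ergodicity for $C^1$ expanding maps and $g$-measures. {\it Ergodic Theory Dynam. Systems} 16, 1996.

\bibitem{Q2} A. Quas. Most expanding maps have no absolutely continuous invariant measure. {\it Studia Math.} 134, 1999.

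\bibitem{Sar} O. Sarig. Subexponential decay of correlations. {\it Invent. Math.} 150, 2002.

\bibitem{Sau} B. Saussol. Absolutely continuous invariant measures for multidimensional expanding maps. {\it Israel J. Math.} 116, 2000.

\bibitem{Th} D. Thomine. A spectral gap for transfer operators of piecewise expanding maps. {\it Discrete Contin. Dyn. Syst.} 30, 2011.

\bibitem{T1} M. Tsujii. Absolutely continuous invariant measures for piecewise real-analytic expanding maps on the plane. {\it Comm. Math. Phys.} 208, 2000.

\bibitem{T2} M. Tsujii. Piecewise expanding maps on the plane with singular ergodic properties. {\it Ergodic Theory Dynam. Systems} 20, 2000.

\bibitem{T3} M. Tsujii. Absolutely continuous invariant measures for expanding piecewise linear maps. {\it Invent. Math.} 143, 2001.

\bibitem{T4} M. Tsujii. Virtually expanding dynamics. arXiv:2203.16103.

\end{thebibliography}

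\end{document}
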